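\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\LJ}{\mathbf{LJ}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\ba}{\mathbb A}
\newcommand{\bs}{\backslash}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\sco}{\mathcal O}
\newcommand{\sce}{\mathcal E}
\newcommand{\scf}{\mathcal F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Thm}{Theorem}[section]
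\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title{Degenerate Whittaker models over division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Archimedean analogue of the M{\oe}glin--Waldspurger dimension formula for all irreducible representations of $\GL_{n,D}$, where $D=\bR$, $\bC$ or $\bH$. It follows unconditionally that the quaternionic Speh representations have unique models. Globally, we show that any one local component of an irreducible space of automorphic forms on $\GL_{n,D}$ determines which of its degenerate Whittaker coefficients are nonzero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Whittaker models owe much of their usefulness to their uniqueness, which turns global integrals into Euler products. On the group $\GL_{n,D}$, where $D$ is a central division algebra of dimension $d^2$ over a local or global field $F$, uniqueness is the exception. One therefore wants to know which nilpotent orbits support models for a given representation, and with what multiplicity. In this paper we answer both questions over Archimedean fields, and the first question over number fields.

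The group $\bH^\times$ already shows what kind of answer to expect. Its only nilpotent orbit is zero, and the corresponding space of functionals on an irreducible representation $\sigma$ is the whole dual of $\sigma$. So the multiplicity is the value of the character at the identity.

In general, nilpotent orbits $\sco_\la$ are indexed by the partitions $\la$ of $n$, and we write $\Wh_\la(\pi)$ for the space of generalized Whittaker functionals on $\pi$ attached to $\sco_\la$. Over a $p$-adic field, M{\oe}glin and Waldspurger \cite{MW87} proved that the coefficient of a maximal orbit in the character expansion of $\pi$ is the dimension of this space. Over an Archimedean field, the character of an irreducible $\pi$ still has a leading term $c(\pi)\widehat\mu_{\la(\pi)}$ at the identity (see Section \ref{sec:BV}). The Archimedean form of the theorem of \cite{MW87} is a conjecture, known in few cases; see \cite{JLLMZ} for a recent account. Matumoto \cite{Mat92} treated representations of maximal Gelfand--Kirillov dimension. For $\GL_n(\bR)$ and $\GL_n(\bC)$, Gomez, Gourevitch and Sahi \cite{GGS17}, using \cite{AGS15,GS15}, determined when $\Wh_\la(\pi)\neq0$. They also showed that $\Wh_{\la(\pi)}(\pi)$ has finite dimension, equal to $1$ for unitary $\pi$. The underlying theory of derivatives was developed further, for quasi-split groups, in \cite{WZ}.

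Our starting point is the work of Cai \cite{Cai}. For an irreducible generic unitary representation $\tau$ of $\GL_k$, Cai uses the Jacquet--Langlands transfer of \cite{Bad08,BR10} to define
\[
\Speh_D(\tau,n)=|\LJ|(\Speh(\tau,nd)).
\]
The main theorem of \cite{Cai} says that this representation has no models outside the closure of the orbit $(k^n)$, and that globally $(k^n)$ is its maximal orbit. It also says that $\Wh_{(k^n)}$ has dimension $1$ over $p$-adic fields. Over $\bH$ it gives the bound $\dim\Wh_{(k^n)}\le1$ under two hypotheses, one on Kirillov models and one on parabolic induction. The case $(k,n)=(2,1)$ is treated there separately, by the theta correspondence.

We remove both hypotheses, replace the bound by an equality, and drop the restriction to Speh representations.

\begin{Thm}\label{thm:main}
Order partitions by dominance.
\begin{enumerate}
\item (Local dimension formula) Let $D=\bR$, $\bC$ or $\bH$. For every irreducible Casselman--Wallach representation $\pi$ of $\GL_{n,D}$ and every partition $\kappa$ of $n$,
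\[
\dim\Wh_\kappa(\pi)=
\begin{cases}
c(\pi)&\text{if }\kappa=\la(\pi),\\
\infty&\text{if }\kappa<\la(\pi),\\
0&\text{otherwise.}
\end{cases}
\]
\item (Local multiplicity one result) Write an irreducible unitary representation $\pi$ of $\GL_{n,\bH}$ as a product of characters and of twists of representations $u(\sigma_j,m_j)$ with $\dim\sigma_j>1$. Then
\[
\dim\Wh_{\la(\pi)}(\pi)=\prod_{m_j\text{ odd}}\dim\sigma_j .
\]
Over every local field of characteristic zero, and for all $D$, $\tau$ and $n$,
\[
\dim\Wh_{(k^n)}(\Speh_D(\tau,n))=1 .
\]
\item (Global result) Let $F$ be a number field, let $\pi$ be an irreducible subrepresentation of the space of automorphic forms on $\GL_{n,D}(\ba)$, and let $v$ be any place of $F$. The Fourier coefficient attached to $\sco_\kappa$ is nonzero on $\pi$ if and only if $\Wh_\kappa(\pi_v)\ne0$. There is a partition $\la(\pi)$ such that this happens exactly for $\kappa\le\la(\pi)$. If $\pi$ is the discrete series corresponding to $\Speh(\tau,m)$, with $\tau$ cuspidal on $\GL_k(\ba)$, then $\la(\pi)=(k^a,b)$, where $n=ak+b$ and $0\le b<k$.
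\end{enumerate}
\end{Thm}

The $p$-adic case of (2) is due to Cai, and the split case was known earlier. To our knowledge, the formula in (1) for general $\pi$ is new for $\bR$ and $\bC$ as well. The last assertion of (3) covers the whole discrete spectrum, while \cite{Cai} covers the case $d\mid m$. For $D=F$, the maximal orbit was computed for the discrete spectrum in \cite{Gin06,JL13}, and for isobaric sums of discrete series in \cite{LX}.

Here is an outline of the proofs. The proof of (1) is local. Root exchange, as in \cite{GGS17} Theorem F, moves the model to a subgroup of the upper triangular unipotent group. Following an idea of \cite{GS15}, we then look for functionals in the Casselman--Jacquet module. The main new step is an exact formula, of Weyl type, for the character of a split torus on the functionals found there (Theorem \ref{thm:char}). Its numerator is the numerator of the character of $\pi$, by the theorem of Hecht and Schmid. Letting the torus element tend to $1$ gives $c(\pi)$. A separate argument shows that for the maximal orbit no functional has been missed.

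The global argument goes back to Piatetski-Shapiro and to Kazhdan--Patterson \cite{KP84} Theorem II.2.5. It is used in \cite{Cai} Section 6.3 for the regular orbit and a finite place. Howe's theorem \cite{Howe81} that the rank of an automorphic representation can be read at one place is an earlier result of the same type. We carry out the Fourier expansion one column at a time, and observe that a certain non-degeneracy survives each step. This gives all orbits and all places.

One consequence is that the $(k^n)$-coefficient of the global representation $\Speh_D(\tau,n)$ is Eulerian, with no condition on $D$ at infinity (Corollary \ref{cor:euler}). This property is sought in \cite{Cai} in order to extend the twisted doubling integrals of \cite{CFGK19} to quaternionic unitary groups.

Section \ref{sec:prelim} sets up the models. Section \ref{sec:characters} studies characters on the split torus. The three parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:arch}, \ref{sec:speh} and \ref{sec:global}. Appendix \ref{app} constructs the operators that we use in place of Kirillov models.

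\section{Preliminaries}\label{sec:prelim}

Let $F$ be a local field of characteristic zero or a number field. Let $\psi$ be a non-trivial unitary character of $F$, respectively of $F\bs\ba$. In this section $D$ may be any central simple algebra over $F$, with reduced trace $\tr$. We use the following notation.
\begin{itemize}
\item $G=G_n=\GL_{n,D}$, and $G_j\subset G_n$ is the upper left corner. Lie algebras are denoted by Gothic letters.
\item $N$ is the upper triangular unipotent subgroup, and $V_j\simeq D^{j-1}$ is its $j$-th column.
\item $P_j=G_{j-1}V_j$ is the mirabolic subgroup of $G_j$, and $\theta(u)=\psi(\tr u_{j-1,j})$ for $u\in V_j$.
\item For a partition $\la$, the transpose is $\la^t$, and $\la^{[r]}$ is obtained by repeating each part $r$ times. The composition $\al(\la)$ lists the parts of $\la$ in non-decreasing order.
\end{itemize}
Over an Archimedean field, a smooth representation means a smooth Fr\'echet representation of moderate growth. Functionals are continuous, and coinvariants are taken modulo the closure of the relations. We write $\pi_K$ for the Harish-Chandra module of $\pi$, and $B^\infty$ for the Casselman--Wallach globalization of a Harish-Chandra module $B$ (\cite{Wal92} Chapter 11).

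\subsection{Degenerate Whittaker models}

A composition $\al=(\al_1,\dots,\al_s)$ of $n$ divides $\{1,\dots,n\}$ into consecutive blocks. Let $C_\al$ be the set of indices that are not first in their block. Every subset of $\{2,\dots,n\}$ arises in this way from exactly one $\al$. For a matrix $u$, put
\[
\varphi_\al(u)=\sum_{j\in C_\al}\tr u_{j-1,j},\qquad \psi_\al(u)=\psi(\varphi_\al(u)).
\]

Suppose that $\al=\al(\la)$. If $i$ is the $a$-th index of a block of size $k$, set $h(i)=2a-k-1$. Give the matrix position $(i,j)$ the degree $h(j)-h(i)$. Let $\fn_\la$ be the space of matrices supported on the positions of degree at least $2$ and the positions of degree $1$ with $i<j$. Put $N_\la=1+\fn_\la$.

\begin{Def}
Locally, set $\Wh_\la(\pi)=\Hom_{N_\la}(\pi,\psi_\al)$. Globally, set
\[
\scf_\la(\phi)(g)=\int_{[N_\la]}\phi(ug)\bar\psi_\al(u)\,du,\qquad [N_\la]=N_\la(F)\bs N_\la(\ba).
\]
\end{Def}

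The grading comes from a neutral element for $\varphi_\al$. Its degree one part lies off the diagonal blocks, so its upper and lower halves are Lagrangian for the form $\varphi_\al([\cdot,\cdot])$. Thus $\Wh_\la$ is the generalized Whittaker space of \cite{GGS17} Section 2.5. For rectangular $\la$, a permutation matrix conjugates $(N_\la,\psi_\al)$ to the pair used in \cite{Cai}.

\begin{Rem}\label{rem:matrix}
If $D=\mathrm M_r(D')$, then the pair attached to $\la$ over $D$ is conjugate to the pair attached to $\la^{[r]}$ over $D'$. Indeed, positions of degree one only join blocks of different sizes.
\end{Rem}

For any composition $\al$, we also define
\[
R_{>j}=\prod_{i\in C_\al,\ i>j}V_i,\qquad R_\al=R_{>1},\qquad W_\al(\pi)=\Hom_{R_\al}(\pi,\psi_\al).
\]
The group $P_j$ normalizes $R_{>j}$ and fixes $\psi_\al$ on it. Hence the space $\pi_{>j}$ of $(R_{>j},\psi_\al)$-coinvariants of $\pi$ is a smooth representation of $P_j$.

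\subsection{Root exchange}

For $D=F$, the local part of the next statement is \cite{GGS17} Theorem F. The method is that of \cite{GRS11} Chapter 7.

\begin{Prop}\label{prop:exchange}
Let $\al=\al(\la)$. Locally, $\Wh_\la(\pi)\simeq W_\al(\pi)$ for every smooth representation $\pi$ of $G$. Globally, for a smooth function $\phi$ on $G(F)\bs G(\ba)$, the function $\scf_\la(\phi)$ vanishes identically if and only if the $(R_\al,\psi_\al)$-coefficient of $\phi$ does.
\end{Prop}

\begin{proof}
Let $e_1<\dots<e_k$ be the indices of the last block, and let $i$ denote an index outside it. Then $h(e_1)\le h(i)\le h(e_k)$. Let $\fn'\subset\fg_{n-k}$ be the algebra attached to the remaining parts of $\la$, and let $\fn''$ be the strictly upper triangular part of the last diagonal block.

Fix an integer $t\ge0$, and compute degrees after adding $t$ to every $h(e_a)$. We define four spaces of matrices by their supports:
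\[
\begin{array}{ll}
\mathfrak b^+:\ (i,e_a)\text{ with }a\ge2\text{, of degree}\ge1;\qquad &\fy:\ (i,e_a)\text{ with }a\ge2\text{, of degree }0;\\[2pt]
\mathfrak b^-:\ (e_a,i)\text{ of degree}\ge3; &\fx:\ (e_a,i)\text{ of degree }2.
\end{array}
\]
Put $\fc=\fn'\oplus\fn''\oplus\mathfrak b^+\oplus\mathfrak b^-$ and $\fn(t)=\fc\oplus\fx$. Then $\fn(t+1)=\fc\oplus\fy$. Moreover, $\fn(0)=\fn_\la$, and for large $t$ we have $\fn(t)=\fn'\oplus\fv_{e_2}\oplus\dots\oplus\fv_{e_k}$.

By comparing degrees, the matrix product of any two of the six summands lies in $\fc$, and $\varphi_\al$ kills all such products except $\fx\fy$ and $\fy\fx$. Also $\fx^2=\fy^2=0$. The rule $(e_a,i)\mapsto(i,e_{a+1})$ is a bijection from the support of $\fx$ to that of $\fy$, and
\[
\varphi_\al([x,y])=\sum_{(e_a,i)}\tr\bigl(x_{e_a,i}\,(y_{i,e_{a+1}}-y_{i-1,e_a})\bigr),\qquad x\in\fx,\ y\in\fy .
\]
Here the term $y_{i-1,e_a}$ is omitted if $i\notin C_\al$. This pairing is unitriangular with respect to $a$, so it is perfect. Thus the abelian groups $X=1+\fx$ and $Y=1+\fy$ normalize $C=1+\fc$ and its character $\psi_\al$, and the commutator puts them in duality.

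In the local case, let $\ell\in\Hom_{CX}(\pi,\psi_\al)$ and $w\in\pi$. Translating $w$ by an element of $X$ multiplies the function $y\mapsto\ell(yw)$ on $Y$ by the corresponding character. So this function is compactly supported in the $p$-adic case. In the Archimedean case, applying $U(\fx)$ to $w$ multiplies it by arbitrary polynomials, while its order of growth is bounded independently of $w$. So it is a Schwartz function, depending continuously on $w$. Therefore $\int_Y\ell(yw)\,dy$ defines an element of $\Hom_{CY}(\pi,\psi_\al)$. By Fourier inversion, integration over $X$ gives the inverse map.

In the global case, expand the $C$-coefficient of $\phi$ along $[X]$. The terms are the left $Y(F)$-translates of the $CX$-coefficient. So one of these two coefficients vanishes identically if and only if the other does. The same holds with $CY$ in place of $CX$.

We may thus replace $\fn_\la$ by $\fn(t)$ with $t$ large. We conclude by induction on the number of blocks, applied to the representation $\pi_{>e_1}$ of $G_{n-k}$, or to the restrictions to $G_{n-k}(\ba)$ of the right translates of the $R_{>e_1}$-coefficient of $\phi$.
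\end{proof}

\subsection{The mirabolic subgroup}

Let $F$ be local and $j\ge2$. The group $G_{j-1}$ acts on the unitary dual $\widehat V_j$ by $\xi^g(u)=\xi(gug^{-1})$. The orbit $\Omega$ of $\theta$ is open, and the stabilizer of $\theta$ is $P_{j-1}$. If $D$ is a division algebra, then $\Omega$ consists of all non-trivial characters.

Let $\sigma$ be a smooth representation of $P_j$. For $\zeta\in C_c^\infty(\widehat V_j)$, write $\zeta(\xi)=\int\check\zeta(u)\xi(u)\,du$ and put $\zeta_\sigma=\int\check\zeta(u)\sigma(u)\,du$. The following result is proved in Appendix \ref{app}.

\begin{Prop}\label{prop:T}
For $f\in C_c^\infty(G_{j-1})$ there are unique continuous operators $T_f^\xi$ on $\sigma$, $\xi\in\Omega$, such that $\xi\mapsto T_f^\xi w$ is smooth and
\[
\sigma(f)\zeta_\sigma w=\int_\Omega\zeta(\xi)\,T_f^\xi w\,d\xi\qquad(\zeta\in C_c^\infty(\Omega),\ w\in\sigma).
\]
They commute with morphisms of representations and have the following properties.
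\begin{enumerate}
\item $T_f^\xi\sigma(u)=\xi(u)T_f^\xi$ for $u\in V_j$.
\item If $\ell$ is a $V_j$-invariant functional, then $\ell\circ T^\theta_f=0$.
\item If $\ell\in\Hom_{V_j}(\sigma,\theta^\gamma)$ with $\gamma\in G_{j-1}$, then, for a smooth positive measure $dp$,
\[
\ell(T_f^\theta w)=\int_{P_{j-1}}f(\gamma^{-1}p)\,\ell(\sigma(\gamma^{-1}p)w)\,dp .
\]
\end{enumerate}
\end{Prop}

Write $\Phi^-(\sigma)$ for the $(V_j,\theta)$-coinvariants of $\sigma$. For $D=\bR$, the second part of the next corollary is in \cite{GGS21} Section 3.

\begin{Cor}\label{cor:T}
\begin{enumerate}
\item A vector $w$ has image zero in $\Phi^-(\sigma)$ if and only if $T_f^\theta w=0$ for all $f$. In particular, $\Phi^-$ preserves injective morphisms.
\item Let $D=\bR$, $\bC$ or $\bH$. If $\Phi^-(\sigma)=0$, then every functional on $\sigma$ is killed by a power of $\fv_j$.
\end{enumerate}
\end{Cor}

\begin{proof}
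By property (1), $T_f^\theta$ factors through $\Phi^-(\sigma)$. Conversely, suppose that $T^\theta_fw=0$ for all $f$. Property (3), with $\gamma=1$ and $f$ concentrated near $1$, shows that every $(V_j,\theta)$-equivariant functional kills $w$. This proves the first part.

In the second part, $\sigma$ has no $(V_j,\xi)$-coinvariants for any $\xi\in\Omega$, so all $T_f^\xi$ vanish. Letting $f$ approximate the identity, we get $\zeta_\sigma=0$ for $\zeta\in C_c^\infty(\Omega)$. Hence, for any functional $\ell$, the Fourier transform of $u\mapsto\ell(\sigma(u)w)$ is supported at the origin, and this function is a polynomial. By moderate growth, its degree is bounded independently of $w$.
\end{proof}

\section{Character expansions}\label{sec:characters}

In this section and the next, $D=\bR$, $\bC$ or $\bH$, and $q=\dim_\bR D$. Representations of $G$ are Casselman--Wallach representations, $\chi_\pi$ is the character of $\pi$, and $\times$ denotes normalized parabolic induction.

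\subsection{The leading term}\label{sec:BV}

For a partition $\la$ with $\la^t=(n_1,\dots,n_k)$, let $I_\la=1_{G_{n_1}}\times\dots\times1_{G_{n_k}}$. The inducing parabolic subgroup has Richardson orbit $\sco_\la$, and the distribution
\[
\widehat\mu_\la(X)=\lim_{t\to0^+}t^{\frac12\dim_\bR\sco_\la}\chi_{I_\la}(\exp tX)
\]
is the Fourier transform of a positive invariant measure on $\sco_\la$ (\cite{BV80}). This fixes our normalization. It is the usual one, because the moment map of the cotangent bundle of a flag variety of type $A$ is birational onto its image.

We recall two known results. In the first, we use that each complex nilpotent orbit contains at most one $G$-orbit.

\begin{Thm}[\cite{BV80,Jos85,SV00}]\label{thm:BV}
For irreducible $\pi$, there are a unique partition $\la=\la(\pi)$ and a number $c(\pi)>0$ such that, as distributions,
\[
\lim_{t\to0^+}t^{\frac12\dim_\bR\sco_\la}\chi_\pi(\exp tX)=c(\pi)\,\widehat\mu_\la(X).
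\]
The associated variety of the annihilator of $\pi$ is the Zariski closure of $\sco_\la$.
\end{Thm}

\begin{Thm}[\cite{Mat87} Corollary 4, \cite{GGS17} Theorem A]\label{thm:vanishing}
Let $\pi$ be irreducible. Suppose that $\Wh_\kappa(\pi)\ne0$, or that $\Hom_N(\pi,\psi_\al)\ne0$ for some rearrangement $\al$ of $\kappa$. Then $\kappa\le\la(\pi)$.
\end{Thm}

\subsection{Restriction to the split torus}

Identify $x\in\bR^n$ with a diagonal matrix. The homology $H_*(\fn,\pi_K)$ is finite-dimensional, so
\[
\sce_\pi(x)=\sum_i(-1)^i\tr\bigl(e^x\mid H_i(\fn,\pi_K)\bigr)
\]
is a finite sum of exponentials. It is additive in $\pi$. Osborne's formula, proved in \cite{HS83} Theorem 3.6, says that
\begin{equation}\label{eq:osborne}
\chi_\pi(e^x)\det(1-\mathrm{Ad}\,e^x\mid\fn)=\sce_\pi(x)\qquad(x_1<\dots<x_n).
\end{equation}
More precisely, this identity holds for regular diagonal $x\in D^n$ with increasing real parts. It shows that $\chi_\pi$ extends analytically to all $e^x$ with increasing real parts.

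Put $\Delta_\pi(x)=e^{-\rho(x)}\sce_\pi(x)$, where $\rho(x)=\frac q2\sum_{i<j}(x_i-x_j)$. On the chamber $x_1<\dots<x_n$,
\[
\Delta_\pi(x)=\chi_\pi(e^x)\prod_{i<j}\Bigl(2\sinh\frac{x_j-x_i}2\Bigr)^q .
\]
For $\pi_i$ a representation of $G_{n_i}$, the formula for induced characters becomes
\begin{equation}\label{eq:shuffle}
\Delta_{\pi_1\times\dots\times\pi_k}(x)=\sum_{(S_1,\dots,S_k)}\Delta_{\pi_1}(x_{S_1})\cdots\Delta_{\pi_k}(x_{S_k}).
\end{equation}
The sum is over ordered set partitions of $\{1,\dots,n\}$ with $|S_b|=n_b$, and $x_S$ is the subsequence of $x$ indexed by $S$.

By the \emph{leading term} of an analytic function we mean the lowest nonzero homogeneous term of its Taylor series at $0$. By \eqref{eq:shuffle}, the leading term of $\Delta_{I_\la}$ is
\begin{equation}\label{eq:p}
p_\la(x)=\sum_{|S_b|=\la^t_b}\ \prod_b\ \prod_{\substack{i,j\in S_b\\ i<j}}(x_j-x_i)^q .
\end{equation}
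Its degree is $\dim_\bR N-\frac12\dim_\bR\sco_\la$. In particular, $\kappa<\la$ implies $\deg p_\kappa>\deg p_\la$.

\begin{Lem}\label{lem:leading}
For irreducible $\pi$, both $\Delta_\pi$ and $\sce_\pi$ have leading term $c(\pi)p_{\la(\pi)}$.
\end{Lem}

\begin{proof}
Conjugation is a submersion from $G\times\{x\in D^n:\mathrm{Re}\,x_1<\dots<\mathrm{Re}\,x_n\}$ onto an open cone in $\fg$. By \eqref{eq:osborne}, for $X$ in this cone $\chi_\pi(\exp tX)$ has a convergent Laurent expansion in $t$, locally uniformly in $X$. The same is true for $I_\la$. So on this cone the two limits in Section \ref{sec:BV} hold pointwise. Comparing them at $x\in\bR^n$ gives the result.
\end{proof}

For a composition $\al$, let $\fa\subset\bR^n$ be the subspace of vectors that are constant on the blocks. Denote the values of $y\in\fa$ on the blocks by $y_1,\dots,y_s$. Put $\fa^-=\{y\in\fa:y_1<\dots<y_s\}$ and $\al!=\prod\al_i!$.

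\begin{Lem}\label{lem:p}
Let $\al=\al(\kappa)$ and $y\in\fa^-$. Then $p_\la(y)>0$ if $\kappa\le\la$, and $p_\la(y)=0$ otherwise. In particular, the $p_\la$ are linearly independent. Moreover,
\[
p_\kappa(y)=\al!\prod_{1\le i<j\le s}(y_j-y_i)^{q\al_i}.
\]
\end{Lem}

\begin{proof}
Each term of \eqref{eq:p} is non-negative at $y$. It is positive exactly when each $S_b$ meets each block at most once. The sizes of these intersections then form a $0$--$1$ matrix with row sums $\al$ and column sums $\la^t$. By the Gale--Ryser theorem, such a matrix exists if and only if $\kappa\le\la$.

If $\kappa=\la$, the matrix is unique: the $i$-th block meets exactly $S_1,\dots,S_{\al_i}$. It accounts for $\al!$ terms. In each of them, two blocks $i<j$ share $\min(\al_i,\al_j)=\al_i$ of the sets $S_b$.
\end{proof}

\subsection{The regular orbit}

Let $Q=LU$ be the standard parabolic subgroup of type $\al$, and let $N_L=N\cap L$. For a Harish-Chandra module $B$ of $L$, put $e(B)=\sum(-1)^i\dim H_i(\fn_L,B)$. We need the regular case of the dimension formula (compare \cite{Mat92,CHM00}) in the following form.

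\begin{Lem}\label{lem:regular}
We have $e(B)=\al!\,\dim\Hom_{N_L}(B^\infty,\psi_\al)$.
\end{Lem}

\begin{proof}
If $B$ is induced from an irreducible representation $\sigma$ of the minimal Levi subgroup, then $\Hom_{N_L}(B^\infty,\psi_\al)$ has dimension $\dim\sigma$ (\cite{Wal92} Theorem 15.4.1). Evaluating \eqref{eq:shuffle} at $0$ for each factor of $L$ gives $e(B)=\al!\dim\sigma$. So the lemma holds for such $B$.

Every irreducible module is a quotient of such a module, so the right side is always finite. It is additive in $B$, by Corollary \ref{cor:T} (1) applied to the columns of $N_L$ in turn. The left side is additive too.

For $D=\bC$ or $\bH$, the modules above span the Grothendieck group. For $D=\bR$, a discrete series of $G_2$ is a principal series minus a finite-dimensional representation. So it remains to consider modules induced from finite-dimensional representations of non-minimal Levi subgroups. For these, $e(B)=0$ by \eqref{eq:shuffle}, since $\Delta_E(0)=0$ for a finite-dimensional representation $E$ of $G_m$ with $m\ge2$. The right side vanishes because the Gelfand--Kirillov dimension is not maximal (\cite{Kos78}).
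\end{proof}

\section{Whittaker supports in the Archimedean case}\label{sec:arch}

Our aim here is Theorem \ref{thm:main} (1). Until Section \ref{sec:proof}, $\pi$ has finite length and $\al$ is an arbitrary composition. We write $\fr$ for the Lie algebra of $R_\al$.

\subsection{The Casselman--Jacquet module}

We recall some facts from \cite{HS83} Section 2. Each $\pi_K/\fu^k\pi_K$ is a Harish-Chandra module of $L$. For $\mu\in\fa_\bC^*$, its generalized $\mu$-weight space is independent of $k$ for large $k$; call it $J_\mu$. The weights of $J=\bigoplus J_\mu$ lie in finitely many translates of the monoid generated by the roots of $\fa$ in $\fu$. Finally,
\begin{equation}\label{eq:HS}
H_*(\fu,\pi_K)\simeq H_*(\fu,J).
\end{equation}
Formal sums $\sum m_\mu e^\mu$ with supports of this kind form a ring, in which $1-e^\beta$ is invertible for each root $\beta$ of $\fu$.

The next lemma is a standard consequence of the Casselman--Wallach theorem. See \cite{CWYZ} for a study of the smooth Casselman--Jacquet functor.

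\begin{Lem}\label{lem:jacquet}
The space of functionals on $\pi$ that are killed by a power of $\fu$ is $\bigoplus_\mu(J_\mu^\infty)'$.
\end{Lem}

\begin{proof}
Let $B=\pi_K/\fu^k\pi_K$. It is enough to show that $\pi/\overline{\fu^k\pi}\simeq B^\infty$. The action map $\fu\otimes B\to B$ extends to the globalizations. The resulting nilpotent action of $\fu$ makes $B^\infty$ a smooth representation of $Q$. The smooth induction $\Ind_Q^GB^\infty$ (unnormalized) is a Casselman--Wallach representation, since it has a finite filtration by ordinary parabolic inductions.

Frobenius reciprocity gives a map $\pi_K\to\Ind_Q^GB^\infty$, which extends to $\pi$. Evaluating at $1$, we obtain a continuous $Q$-map $\pi\to B^\infty$ that extends $\pi_K\to B$. Hence $B\to\pi/\overline{\fu^k\pi}$ is injective. Its image is dense and admissible, so it is the Harish-Chandra module of the target.
\end{proof}

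Let $\fn$ act on the dual $\pi'$ by the twisted action $Z\cdot\ell=d\psi_\al(Z)\ell-\ell\circ\pi(Z)$. All cohomology below refers to this action. Fix a basis of $\fn$ made of root vectors, and let $\mathcal Y\subset\pi'$ be the space of functionals killed by a power of each basis element. Since these elements are ad-nilpotent, $\mathcal Y$ is stable under the contragredient action of $\fg$. By the theorems of Poincar\'e--Birkhoff--Witt and Lie, each element of $\mathcal Y$ generates a finite-dimensional nilpotent $\fn$-module.

Lemma \ref{lem:jacquet} gives $\mathcal Y=\bigoplus\mathcal Y_\mu$, where $\mathcal Y_\mu=\mathcal Y\cap(J_\mu^\infty)'$ is an $\mathfrak l$-module and
\begin{equation}\label{eq:H0}
H^0(\fn_L,\mathcal Y_\mu)=\Hom_{N_L}(J_\mu^\infty,\psi_\al).
\end{equation}

\begin{Def}
Set $W^0_\al(\pi)=W_\al(\pi)\cap\mathcal Y=H^0(\fr,\mathcal Y)$, and let $m_\mu=\dim(W_\al(\pi)\cap\mathcal Y_\mu)$.
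\end{Def}

Since $\fa$ preserves $W_\al(\pi)$, we have $\dim W_\al^0(\pi)=\sum m_\mu$.

\subsection{A vanishing result}

The following is a variant of Kashiwara's lemma. Related statements appear in \cite{Kos78,AGS15}.

\begin{Lem}\label{lem:acyclic}
For $i>0$, we have $H^i(\fr,\mathcal Y)=0$ and $H^i(\fn_L,\mathcal Y_\mu)=0$.
\end{Lem}

\begin{proof}
We first treat one column. Let $M$ be a $\mathfrak p_j$-module on which $\fv_j$ acts with generalized eigenvalue $\xi=-d\theta$. Choose a basis $Z_1,\dots,Z_m$ of $\fv_j$ and put $z_a=Z_a-\xi(Z_a)$. These operators commute and are locally nilpotent, so $\bC[[z_1,\dots,z_m]]$ acts on $M$. We claim that their Koszul complex has cohomology only in degree zero.

As the orbit of $\theta$ is open, there are $A_a\in\fg_{j-1}\otimes_\bR\bC$ with $\xi([A_a,Z_b])=\delta_{ab}$. The matrix $([A_a,z_b])$ is then invertible over $\bC[[z_1,\dots,z_m]]$. Multiplying the $A_a$ on the left by its inverse gives operators $\partial_a$ on $M$ with $[\partial_a,z_b]=\delta_{ab}$. If $z_1^{k+1}w=0$, then $z_1^k$ kills $w+\frac1{k+1}z_1\partial_1w$. By induction on $k$, the operator $z_1$ is surjective. Its kernel is stable under $z_a$ and $\partial_a$ for $a\ge2$, and the claim follows by induction on $m$.

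Now $H^0(\fr_{>j},\mathcal Y)$ is a $\mathfrak p_j$-module, and the claim applies to it when $j\in C_\al$. Descending induction on $j$ and the Hochschild--Serre spectral sequence give the first assertion. The second follows in the same way, using the columns of each factor of $L$.
\end{proof}

\subsection{A character identity}

\begin{Thm}\label{thm:char}
The numbers $m_\mu$ are finite, and for $y\in\fa^-$ we have the absolutely convergent expansion
\[
\sum_\mu m_\mu e^{\mu(y)}=\frac{\sce_\pi(y)}{\al!\,\prod_{1\le i<j\le s}(1-e^{y_i-y_j})^{q\al_i}}.
\]
In particular, $\dim W_\al^0(\pi)$ is additive in $\pi$.
\end{Thm}

\begin{proof}
Write $\fu=\fu_0\oplus\fu_1$, where $\fu_0=\bigoplus_{j\notin C_\al}\fv_j$ and $\fu_1=\fu\cap\fr$. Then $\fr=\fn_L\ltimes\fu_1$. For an $\fa$-stable subspace $E\subset\fu$, let $\Lambda(E)=\prod(1-e^\beta)$, where $\beta$ runs over the weights of $E\otimes_\bR\bC$ with multiplicity.

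The spectral sequence of the subalgebra $\fn_L\subset\fr$ has first page
\[
E_1^{a,b}=H^b\bigl(\fn_L,\Hom(\wedge^a\fu_1,\mathcal Y)\bigr)
\]
and converges to $H^{a+b}(\fr,\mathcal Y)$. It is graded by $\fa_\bC^*$, with $\Hom((\wedge^a\fu_1)_\beta,\mathcal Y_\mu)$ in degree $\mu+\beta$. Each weight space $(\wedge^a\fu_1)_\beta$ has an $\fn_L$-stable filtration with trivial quotients. By Lemma \ref{lem:acyclic}, $E_1^{a,b}=0$ for $b>0$, and $E_1^{a,0}$ has the same graded dimension as $\Hom(\wedge^a\fu_1,H^0(\fn_L,\mathcal Y))$. This dimension is finite in each degree. By the same lemma, the abutment is $W_\al^0(\pi)$ in degree zero. Taking Euler characteristics, and using \eqref{eq:H0} and Lemma \ref{lem:regular}, we get
\[
\al!\sum_\mu m_\mu e^\mu=\Lambda(\fu_1)\sum_\mu e(J_\mu)e^\mu .
\]

On the other hand, by the spectral sequence of the ideal $\fu\subset\fn$ and \eqref{eq:HS}, the coefficient of $e^\mu$ in $\sce_\pi|_\fa$ is
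\[
\sum_a(-1)^ae\bigl(H_a(\fu,J)_\mu\bigr)=\sum_a(-1)^ae\bigl((\wedge^a\fu\otimes J)_\mu\bigr).
\]
For a finite-dimensional representation $E$ of $L$, we have $e(E\otimes B)=\dim E\cdot e(B)$, again by filtering $E$. Hence
\[
\sce_\pi|_\fa=\Lambda(\fu)\sum_\mu e(J_\mu)e^\mu=\al!\,\Lambda(\fu_0)\sum_\mu m_\mu e^\mu .
\]
The weight $y_i-y_j$ occurs in $\fu_0$ with multiplicity $q\al_i$. It remains to expand $\Lambda(\fu_0)^{-1}$ in geometric series, which converge absolutely on $\fa^-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (1)}\label{sec:proof}

Let $\pi$ be irreducible and $\la=\la(\pi)$.

\begin{Lem}\label{lem:count}
We have $\dim W^0_{\al(\la)}(\pi)=c(\pi)$. If $\kappa<\la$, then $\dim W^0_{\al(\kappa)}(\pi)=\infty$.
\end{Lem}

\begin{proof}
Let $\kappa\le\la$ and $\al=\al(\kappa)$. Fix $y\in\fa^-$ and put $S(t)=\sum m_\mu e^{t\mu(y)}$. By Theorem \ref{thm:char} and Lemmas \ref{lem:leading} and \ref{lem:p},
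\[
S(t)\sim c(\pi)\,\frac{p_\la(y)}{p_\kappa(y)}\,t^{\deg p_\la-\deg p_\kappa}\qquad(t\to0^+),
\]
and the constant is positive. If $\kappa<\la$, then $S(t)$ is unbounded, so the sum is infinite.

If $\kappa=\la$, then $S(t)\to c(\pi)$. The imaginary part of $\mu(y)$ takes only finitely many values on the support. So for small $t$,
\[
\mathrm{Re}\,S(t)\ge\tfrac12\sum m_\mu e^{t\,\mathrm{Re}\,\mu(y)}.
\]
By Fatou's lemma, $\sum m_\mu$ is finite. It is therefore equal to $\lim S(t)=c(\pi)$.
\end{proof}

\begin{Lem}\label{lem:all}
We have $W_{\al(\la)}(\pi)=W^0_{\al(\la)}(\pi)$.
\end{Lem}

\begin{proof}
We build a composition $\al$ by deciding, for $j=n,n-1,\dots,2$ in turn, whether $j\in C_\al$. At step $j$ the representation $\pi_{>j}$ is already defined, and we put $j$ in $C_\al$ exactly when $\Phi^-(\pi_{>j})\ne0$. Then $W_\al(\pi)\ne0$. By construction, $(\al_s,\dots,\al_1)$ is the lexicographically largest sequence with this property. Lemma \ref{lem:count} therefore gives
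\[
(\al_s,\dots,\al_1)\ge_{\mathrm{lex}}\la .
\]

Let $\ell\in W_\al(\pi)$. For $j\in C_\al$, the twisted action of $\fv_j$ kills $\ell$. For $j\notin C_\al$, we view $\ell$ as a functional on $\pi_{>j}$, and Corollary \ref{cor:T} (2) shows that a power of $\fv_j$ kills it. Thus $W_\al(\pi)=W^0_\al(\pi)$.

In particular $\mathcal Y\ne0$, so $\Hom_N(\pi,\psi_\al)\ne0$ by Engel's theorem. Let $\kappa$ be the partition obtained by sorting $\al$. By Theorem \ref{thm:vanishing}, $\kappa\le\la$, and so
\[
(\al_s,\dots,\al_1)\le_{\mathrm{lex}}\kappa\le_{\mathrm{lex}}\la .
\]
Hence $\al=\al(\la)$.
\end{proof}

Theorem \ref{thm:main} (1) follows from Proposition \ref{prop:exchange}, Theorem \ref{thm:vanishing} and these two lemmas.

\subsection{Reducible representations}

\begin{Cor}\label{cor:length}
Let $\pi$ have composition factors $\pi_1,\dots,\pi_l$, and suppose that no $\la(\pi_i)$ is strictly greater than $\kappa$. Then
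\[
\dim\Wh_\kappa(\pi)=\sum_{\la(\pi_i)=\kappa}c(\pi_i).
\]
\end{Cor}

\begin{proof}
Let $\al=\al(\kappa)$. By Theorem \ref{thm:char} and the left exactness of $W_\al$,
\[
\sum_i\dim W^0_\al(\pi_i)=\dim W^0_\al(\pi)\le\dim W_\al(\pi)\le\sum_i\dim W_\al(\pi_i).
\]
Both ends are equal to the stated sum.
\end{proof}

The next result contains the hypothesis on parabolic induction made in \cite{Cai} Section 6.5. Partitions are added part by part.

\begin{Cor}\label{cor:product}
Let $\pi_1,\dots,\pi_k$ be irreducible, $\pi=\pi_1\times\dots\times\pi_k$ and $\la=\sum\la(\pi_i)$. Then $\dim\Wh_\la(\pi)=\prod c(\pi_i)$. If $\pi$ is irreducible, then $\la(\pi)=\la$.
\end{Cor}

\begin{proof}
By \eqref{eq:shuffle} and \eqref{eq:p}, the leading term of $\Delta_\pi$ is $\prod c(\pi_i)\cdot p_\la$. The leading terms attached to the composition factors $\sigma$ of $\pi$ are positive on the chamber, so they cannot cancel. Hence $\deg p_{\la(\sigma)}\ge\deg p_\la$, and no $\la(\sigma)$ is strictly greater than $\la$. By linear independence, $\sum_{\la(\sigma)=\la}c(\sigma)=\prod c(\pi_i)$. Now apply Corollary \ref{cor:length}.
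\end{proof}

\section{Quaternionic Speh representations}\label{sec:speh}

We now take $D=\bH$ and compute $\la(\pi)$ and $c(\pi)$ for all irreducible unitary $\pi$. Twisting by a character changes neither invariant.

\subsection{Unitary dual}

Let $\nu$ be the reduced norm. For an irreducible unitary representation $\sigma$ of $\bH^\times$ with $\dim\sigma>1$, let $u(\sigma,m)$ be the Langlands quotient of $\nu^{\rho_1}\sigma\times\dots\times\nu^{\rho_m}\sigma$, where $\rho_i=\frac{m+1}2-i$.

If $a-b$ is a positive integer, let $\eta(a,b)$ be the irreducible representation of $\bH^\times$ of dimension $a-b$ on which $t>0$ acts by $t^{a+b}$. Extend the notation by $\eta(b,a)=-\eta(a,b)$ and $\eta(a,a)=0$. For $l\ge1$, let $\delta_l$ be the discrete series of $\GL_2(\bR)$ corresponding to $\eta(\frac l2,-\frac l2)$, and put
\[
\pi_{l,m}=|\LJ|(\Speh(\delta_l,m)).
\]
We use the following results of \cite{BR10} (Sections 1.2--1.4, 13 and 14).
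\begin{enumerate}
\item Every irreducible unitary representation of $G_n$ is a product of characters of groups $G_a$ and of twists of representations $u(\sigma,m)$.
\item The map $|\LJ|$ is compatible with products and twists, and it sends characters of $\GL_{2a}(\bR)$ to characters of $G_a$.
\item For $l>1$, $\pi_{l,m}=u(\eta(\frac l2,-\frac l2),m)$. The representation $\pi_{1,m}$ is the product of a character of $G_{\lceil m/2\rceil}$ and a character of $G_{\lfloor m/2\rfloor}$.
\item For all $l\geq 1$, in the Grothendieck ring,
\begin{equation}\label{eq:det}
\pi_{l,m}=\pm\det\Bigl(\eta\bigl(\tfrac l2+\rho_i,\,-\tfrac l2+\rho_j\bigr)\Bigr)_{1\le i,j\le m}.
\end{equation}
\end{enumerate}
Formula \eqref{eq:det} is obtained from Zuckerman's formula for a character of $\GL_m(\bC)$ by cohomological induction, which commutes with $\LJ$.

\subsection{The multiplicities}

\begin{Prop}\label{prop:blocks}
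We have $\la(\pi_{l,m})^t=(\lceil m/2\rceil,\lfloor m/2\rfloor)$. Moreover, $c(\pi_{l,m})=1$ for even $m$, and $c(\pi_{l,m})=l$ for odd $m$.
\end{Prop}

\begin{proof}
Let $A(s)=\det(e^{\rho_is_j})$. This function is alternating, so it vanishes to order at least $\binom m2$ at $0$. We have $\Delta_{\eta(a,b)}(x)=(a-b)e^{(a+b)x}$. By \eqref{eq:shuffle} and \eqref{eq:det},
\begin{align*}
\pm\Delta_{\pi_{l,m}}(x)
&=\sum_{\omega,\omega'\in \mathfrak S_m}\mathrm{sgn}(\omega\omega')\prod_{j=1}^m\bigl(l+\rho_{\omega(j)}-\rho_{\omega'(j)}\bigr)e^{(\rho_{\omega(j)}+\rho_{\omega'(j)})x_j}\\
&=\sum_{S\subset\{1,\dots,m\}}l^{m-|S|}\Bigl[\prod_{j\in S}\Bigl(\frac\partial{\partial s_j}-\frac\partial{\partial t_j}\Bigr)A(s)A(t)\Bigr]_{s=t=x}.
\end{align*}
Exchanging $s$ and $t$ shows that the terms with $|S|$ odd are zero. The term indexed by $S$ vanishes to order at least $m(m-1)-|S|$. So the sum vanishes to order at least
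\[
r=m(m-1)-2\lfloor m/2\rfloor .
\]
Its homogeneous part of degree $r$ is $l^{m-2\lfloor m/2\rfloor}P$, for a polynomial $P$ that does not depend on $l$.

Let $\la^t=(\lceil m/2\rceil,\lfloor m/2\rfloor)$. Then $\deg p_\la=4\binom{\lceil m/2\rceil}2+4\binom{\lfloor m/2\rfloor}2=r$. For $l=1$ the leading term is $p_\la$, by item (3) above. Hence $P=\pm p_\la$. The proposition follows from Lemma \ref{lem:leading}, the linear independence of the $p_\kappa$, and the positivity of $c$.
\end{proof}

Combining this with Corollary \ref{cor:product}, we obtain the following.

\begin{Thm}\label{thm:unitary}
Let $\pi$ be an irreducible unitary representation of $\GL_{n,\bH}$, written as a product of characters of groups $G_{a_i}$ and of twists of representations $u(\sigma_j,m_j)$. The parts of $\la(\pi)^t$ are the nonzero numbers among $a_i$, $\lceil m_j/2\rceil$ and $\lfloor m_j/2\rfloor$, and
\[
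\dim\Wh_{\la(\pi)}(\pi)=\prod_{m_j\text{ odd}}\dim\sigma_j .
\]
In particular, $\pi$ has a unique model if and only if every $m_j$ is even.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Only the statement on Speh representations remains. For $p$-adic $F$ it is proved in \cite{Cai} Section 4.5. For $D=\bR$ or $\bC$, see \cite{Cai} Section 4.2 and \cite{GGS17} Corollary G.

Let $D=\bH$. The representation $\tau$ is a product of $k_1$ characters of $\bR^\times$ and $k_2$ twists of representations $\delta_l$, with $k_1+2k_2=k$. So $\Speh_\bH(\tau,n)$ is a product of $k_1$ characters of $G_n$ and $k_2$ twists of representations $\pi_{l,2n}$. These factors have partitions $(1^n)$ and $(2^n)$ respectively, and all have $c=1$. By Corollary \ref{cor:product}, $\Speh_\bH(\tau,n)$ has partition $(k^n)$ and multiplicity $1$.
\end{proof}

\section{A global non-vanishing result}\label{sec:global}

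Let $D$ be a central division algebra over a number field $F$. Let $\pi\simeq\otimes'\pi_v$ be an irreducible subrepresentation of the space of automorphic forms on $G(\ba)$. We replace its Archimedean components by their Casselman--Wallach globalizations, to which the embedding into smooth functions extends.

\subsection{A local-global principle}

Fix a place $v$ and a composition $\al$. Write $\pi^v$ for the restricted tensor product of the other components, and $\phi_{w\otimes w'}$ for the form attached to $w\in\pi_v$ and $w'\in\pi^v$. Put $\sigma_j=(\pi_v)_{>j}$. The integral
\[
B_j(w,w')=\int_{[R_{>j}]}\phi_{w\otimes w'}(u)\bar\psi_\al(u)\,du
\]
defines a bilinear form on $\sigma_j\times\pi^v$. It is continuous in $w$ and invariant under the diagonal action of $P_j(F)$.

\begin{Prop}\label{prop:kernel}
For $1\le j\le n$, the space $K_j=\{w\in\sigma_j:B_j(w,\pi^v)=0\}$ is zero.
\end{Prop}

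\begin{proof}
The subspace $K_j$ is closed and stable under $P_j(F)$. As $P_j(F)$ is dense in $P_j(F_v)$, it is stable under $P_j(F_v)$. In the same way, $K_n\subset\pi_v$ is stable under $G(F_v)$. It is a proper subspace, so $K_n=0$.

Suppose that $K_j=0$, with $j\ge2$. If $j\notin C_\al$, then $B_{j-1}=B_j$ and there is nothing to prove. Let $j\in C_\al$, so that $\sigma_{j-1}=\Phi^-(\sigma_j)$. Let $w\in\sigma_j$ have its image in $K_{j-1}$. By Corollary \ref{cor:T} (1), we must show that $T_f^\theta w=0$ for all $f\in C_c^\infty(G_{j-1}(F_v))$.

Fix $w'\in\pi^v$. For a character $\xi$ of $[V_j]$, define $\ell_\xi\in\Hom_{V_j(F_v)}(\sigma_j,\xi_v)$ by
\[
\ell_\xi(z)=\int_{[V_j]}B_j(u_vz,u^vw')\bar\xi(u)\,du .
\]
If $\xi$ is trivial, then $\ell_\xi(T_f^\theta w)=0$ by Proposition \ref{prop:T} (2). Otherwise, since $D$ is a division algebra, $\xi=\theta^\gamma$ for some $\gamma\in G_{j-1}(F)$. A change of variables gives $\ell_\xi(z)=B_{j-1}(\gamma_vz,\gamma^vw')$. Thus for $p\in P_{j-1}(F_v)$,
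\[
\ell_\xi(\gamma_v^{-1}pw)=B_{j-1}(pw,\gamma^vw')=0,
\]
because $K_{j-1}$ is stable under $p$. By Proposition \ref{prop:T} (3), $\ell_\xi(T_f^\theta w)=0$ in this case too.

So all Fourier coefficients of the continuous function $u\mapsto B_j(u_vT_f^\theta w,u^vw')$ on $[V_j]$ vanish. Hence $B_j(T_f^\theta w,w')=0$. Since $w'$ was arbitrary, $T^\theta_fw\in K_j=0$.
\end{proof}

\begin{Thm}\label{thm:localglobal}
For every partition $\kappa$ of $n$ and every place $v$, the coefficient $\scf_\kappa$ is nonzero on $\pi$ if and only if $\Wh_\kappa(\pi_v)\ne0$.
\end{Thm}

\begin{proof}
Take $\al=\al(\kappa)$. By Proposition \ref{prop:kernel}, $B_1\ne0$ if and only if $\sigma_1\ne0$, that is, if and only if $W_\al(\pi_v)\ne0$. Now apply both parts of Proposition \ref{prop:exchange}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (3)}

\begin{Cor}\label{cor:orbit}
Let $v$ be Archimedean, or a place where $D$ splits. Write $D_v=\mathrm M_r(D')$ with $D'$ a division algebra, and let $\mu$ be the partition of $nr$ giving the maximal orbit of $\pi_v$ over $D'$. Define $\la=\la(\pi)$ by
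\[
\la_1+\dots+\la_j=\Bigl\lfloor\frac{\mu_1+\dots+\mu_{jr}}r\Bigr\rfloor\qquad(1\le j\le n).
\]
Then $\la$ is a partition of $n$, and $\scf_\kappa$ is nonzero on $\pi$ if and only if $\kappa\le\la$. In particular, $\la$ does not depend on $v$.
\end{Cor}

\begin{proof}
By Remark \ref{rem:matrix}, $\Wh_\kappa(\pi_v)\ne0$ if and only if $\kappa^{[r]}\le\mu$. Here we use Theorem \ref{thm:main} (1) at Archimedean places. At split finite places, the existence of a unique maximal orbit and this criterion are \cite{MW87} Section II.2 and \cite{GGS17} Theorem E.

The partial sums of $\mu$ form a concave sequence, and those of $\kappa^{[r]}$ are linear between consecutive multiples of $r$. So $\kappa^{[r]}\le\mu$ if and only if $r(\kappa_1+\dots+\kappa_j)\le\mu_1+\dots+\mu_{jr}$ for all $j$. This says that the partial sums of $\kappa$ are bounded by those of $\la$. Finally, $\mu_{(j-1)r+1}\ge\la_j\ge\mu_{jr}$, so $\la$ is non-increasing. We conclude by Theorem \ref{thm:localglobal}.
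\end{proof}

Let $\pi$ be a discrete series. By \cite{Bad08} Theorem 5.1 and \cite{BR10} Theorem 18.1, it corresponds to some $\Speh(\tau,m)$, with $\tau$ cuspidal on $\GL_k(\ba)$ and $km=nd$. At a split place, $\pi_v=\Speh(\tau_v,m)$, so $r=d$ and $\mu=(k^m)$ (\cite{Cai} Section 4.2). The partial sums of $\la(\pi)$ are then $\min(jk,n)$. Hence $\la(\pi)=(k^a,b)$, and the proof of Theorem \ref{thm:main} is complete.

\begin{Cor}\label{cor:euler}
For every cuspidal $\tau$ on $\GL_k(\ba)$, every $D$ and every $n$, the coefficient $\scf_{(k^n)}$ is nonzero on $\Speh_D(\tau,n)$. On pure tensors it is a product of local functionals.
\end{Cor}

\begin{proof}
The non-vanishing, first proved in \cite{Cai}, is the case $b=0$ above. If $D_v=\mathrm M_r(D')$, the local component at $v$ is $\Speh_{D'}(\tau_v,nr)$. By Remark \ref{rem:matrix} and Theorem \ref{thm:main} (2), every local space of functionals is one-dimensional. This gives the factorization.
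\end{proof}

\appendix

\section{A substitute for Kirillov models}\label{app}

We prove Proposition \ref{prop:T}. The argument is a soft form of the imprimitivity theorems of \cite{BZ76} Section 5 and \cite{dC91}, and it does not need $\sigma$ to be admissible or unitary.

\subsection{Basic setup}

Put $H=G_{j-1}$. For $f\in C_c^\infty(H)$ and $w\in\sigma$, consider the $\sigma$-valued distribution
\[
T_{f,w}(\zeta)=\sigma(f)\zeta_\sigma w
\]
on $\Omega$. Let $H$ act on $f$ by right translation, and on $\zeta$ by $(g\zeta)(\xi)=\zeta(\xi^g)$. Then $\sigma(gf)=\sigma(f)\sigma(g)^{-1}$ and $(g\zeta)_\sigma=\sigma(g)\zeta_\sigma\sigma(g)^{-1}$. Hence
\begin{equation}\label{eq:invariance}
T_{gf,\,\sigma(g)w}(g\zeta)=T_{f,w}(\zeta)\qquad(g\in H).
\end{equation}

\begin{Lem}
The distribution $T_{f,w}$ is a smooth function on $\Omega$. Its value at each point depends continuously on $w$.
\end{Lem}

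\begin{proof}
If $F$ is $p$-adic, then $f$ and $w$ are fixed by a compact open subgroup of $H$. By \eqref{eq:invariance}, so is $T_{f,w}$. The orbits of this subgroup on $\Omega$ are open, so $T_{f,w}$ is a locally constant function.

Let $F$ be Archimedean. Fix compact subsets of $H$ and $\Omega$, and a continuous seminorm $|\cdot|$ on $\sigma$. By moderate growth, there are an integer $M$ and a continuous seminorm $|\cdot|'$ such that
\[
|T_{f,w}(\zeta)|\le\|f\|_\infty\,\|\zeta\|_{C^M}\,|w|'
\]
for all $w$ and all $f$, $\zeta$ supported in these sets. Differentiating \eqref{eq:invariance} gives
\[
T_{f,w}(Z\zeta)=-T_{Zf,w}(\zeta)-T_{f,Zw}(\zeta)\qquad(Z\in\mathfrak h).
\]
The vector fields coming from $\mathfrak h$ span the tangent spaces of $\Omega$. It follows that all partial derivatives of $T_{f,w}$ have order at most $M$ with respect to $|\cdot|$, with bounds that are continuous in $w$. So after multiplication by a cutoff function, the Fourier transform of $T_{f,w}$ decreases rapidly in every seminorm, again with bounds continuous in $w$. Since $\sigma$ is complete, Fourier inversion proves the lemma.
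\end{proof}

\subsection{Proof of Proposition \ref{prop:T}}

Let $T_f^\xi w$ be the value of $T_{f,w}$ at $\xi$. Uniqueness is clear, and it implies compatibility with morphisms. For $u\in V_j$, replacing $w$ by $\sigma(u)w$ has the same effect as replacing $\zeta(\xi)$ by $\xi(u)\zeta(\xi)$. This gives (1).

Let $\ell\in\Hom_{V_j}(\sigma,\xi)$, where $\xi$ is any unitary character. Then $\ell\circ\sigma(g)$ is $\xi^g$-equivariant, so
\[
\ell(T_{f,w}(\zeta))=\int_Hf(g)\,\zeta(\xi^g)\,\ell(\sigma(g)w)\,dg .
\]
If $\xi$ is trivial, this vanishes for all $\zeta\in C_c^\infty(\Omega)$, which gives (2). If $\xi=\theta^\gamma$, replace $g$ by $\gamma^{-1}g$ and integrate along the fibers of the submersion $g\mapsto\theta^g$. The fiber over $\theta$ is $P_{j-1}$, and we obtain (3). \qed

\end{document}
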